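\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exam}[thm]{Example}
\newtheorem{note}[thm]{}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\calW{{\mathcal W}}
\def\afrak{{\mathfrak a}}
\def\bfrak{{\mathfrak b}}
\def\cfrak{{\mathfrak c}}
\def\mfrak{{\mathfrak m}}
\def\pfrak{{\mathfrak p}}
\def\bfq{{\mathbf q}}
\def\spec{\operatorname{Spec}}

\begin{document}

\title{Prime Ideals of Infinite Height in Noetherian Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A left and right noetherian domain having a prime ideal of infinite height is
constructed over an arbitrary field $k$. Thus the finiteness of heights in
commutative noetherian rings does not extend to noncommutative ones. The ideal
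is the unique maximal ideal of the ring; it has codimension one, and on each
side it is projective and generated by two elements. The ring is an idealizer
in a localized quantum affine space whose parameters are independent
polynomials, and its prime spectrum is determined completely. When $k$ is
countable, a generic quantum torus of infinite rank is used to obtain an
example which is finitely generated as a $k$-algebra.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the height of a prime ideal in a noncommutative noetherian
ring. We show that it can be infinite, even in a finitely generated algebra
over a field. Throughout, \emph{noetherian} means both left and right
noetherian.

\begin{note} {\bf Background and context.}
By Krull's height theorem, a prime ideal generated by $n$ elements in a
commutative noetherian ring has height at most $n$. In particular, all heights
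are finite, although Nagata \cite{Nag} showed that they need not be bounded.
It is an old question whether heights remain finite when commutativity is
dropped. The question is usually raised together with a weaker one, whether
noetherian rings satisfy the descending chain condition on prime ideals (cf.\
the test problems in \cite[Appendix]{GooWar}). Positive results are known for
rings with a polynomial identity \cite{Sma}, and for primes having normalizing
sequences of generators \cite[\S4.1]{McCRob}. In the other direction,
Jategaonkar \cite{Jat} constructed one-sided principal ideal domains with
infinite descending chains of primes. Those rings are noetherian on one side
only. To our knowledge, no two-sided noetherian ring with a prime of infinite
height has been found.

The earlier work closest to ours is that of Stafford \cite{Sta}. Extending
Robson's theory of idealizers \cite{Rob}, he idealized at right ideals with
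nonartinian factors and obtained noetherian rings with unexpected ideal
structure. One of them is a domain with a minimal nonzero ideal whose factor
ring is a polynomial ring in any prescribed number of variables. In the
noetherian examples of this type known to us, the overring has finite Krull
dimension and all heights are finite.

The independent parameters used here parallel a device of Goodearl and Letzter
\cite[\S2]{GooLet}. To construct semiclassical limits of quantum affine
spaces, they replace the scalar parameters by polynomials, which are units in
a localized polynomial ring, and they form a twisted monoid algebra over that
ring. The polynomials are chosen so that they generate a free abelian group on
which both a specialization map and an additive character are injective
\cite[Lemmas 2.7, 2.8]{GooLet}. Thus neither map creates a relation among the
parameters, and so neither creates new central elements. We need no Poisson
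bracket, but we use both kinds of injectivity, now for infinitely many
parameters and infinitely many specializations at once.
\end{note}

\begin{note} {\bf Main results.}
Let $k$ be any field. First, we construct a noetherian domain $R$ over $k$
with a unique maximal ideal $M$, such that $R/M\cong k$ and \emph{$M$ has
infinite height} (Corollary \ref{maincor}). On either side, $M$ is a
projective module with two generators. Hence the height of a prime is
controlled neither by its number of one-sided generators nor by its projective
dimension. Second, we list all the primes of $R$ and the inclusions among them
(Theorem \ref{mainthm}). Third, we show that $R$ can be taken to be a finitely
generated $k$-algebra whenever $k$ is countable (Theorem \ref{affinethm}). In
particular, there is an example which is finitely generated as a ring.

We do not settle the weaker question. Our rings satisfy the descending chain
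condition on primes: the chains below $M$ are finite, but their lengths are
unbounded.
\end{note}

\begin{note}
Section 2 equips Nagata's ring with an automorphism having very few invariant
ideals and invariant elements. The idealizers and the first examples appear in
Section 3. Section 4 shows that generic quantum tori of infinite rank are
noetherian, and Section 5 uses them to produce the finitely generated
examples.
\end{note}

\begin{note}
Recall that the \emph{height} of a prime ideal $P$ is the supremum of the
lengths $n$ of chains of primes $P_0\subsetneq P_1\subsetneq\cdots\subsetneq
P_n=P$. An ideal is \emph{completely prime} if its factor ring is a domain,
and a $k$-algebra is \emph{affine} if it is finitely generated. Given an
automorphism $\sigma$ of a ring $T$, we call a subset $I\subseteq T$
\emph{stable} if $\sigma(I)=I$, and we write $V^\sigma$ for the set of fixed
points in any set $V$ on which $\sigma$ acts. In the skew-Laurent ring
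$T[t^{\pm1};\sigma]$ we have $ta=\sigma(a)t$ for $a\in T$. This ring is
noetherian if $T$ is, and it is a domain if $T$ is \cite[Chapter 1]{GooWar}.
\end{note}

\section{Construction of the Coefficient Ring}

\begin{setup} \label{setup}
The following data remain fixed for the whole paper.

(i) $k$ is a field, $\Lambda=k[z_1^{\pm1},z_2^{\pm1}]$, and $L=k(z_1,z_2)$.

(ii) $\sigma$ is the $k$-algebra automorphism of $\Lambda$, and of $L$, with
$\sigma(z_1)=z_2$ and $\sigma(z_2)=z_1z_2$.

(iii) $f_l=z_2+z_1+z_1^2+\cdots+z_1^l$ for $l\ge1$, and $\lambda_j=f_{2j}$ for
$j\ge1$. (The $f_l$ with $l$ odd are reserved for Section 5.)

(iv) The positive integers are partitioned into the \emph{blocks} $B_1=\{1\}$,
$B_2=\{2,3\}$, $B_3=\{4,5,6\},\dots$, so that $|B_n|=n$. The collection of all
subsets of blocks, including $\varnothing$, is denoted $\calW$.

(v) $C_0=L[x_1,x_2,\dots]$ is a commutative polynomial ring, to which $\sigma$
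is extended by $\sigma(x_j)=\lambda_jx_j$. For a finitely supported sequence
of integers $s=(s_j)$, we write $x^s=\prod_j x_j^{s_j}$ and
$\lambda^s=\prod_j\lambda_j^{s_j}$. Thus $\sigma(x^s)=\lambda^sx^s$.

(vi) $C$ is the localization of $C_0$ at the complement of the union of the
prime ideals $\langle x_j\mid j\in B_n\rangle$, for $n\ge1$. These primes are
stable, so $\sigma$ extends to an automorphism of $C$.
\end{setup}

\begin{note} \label{nagata}
For $w\in\calW$, let $\pfrak_w$ be the ideal of $C$ generated by the $x_j$
with $j\in w$, and set $\mfrak_n=\pfrak_{B_n}$. The $\pfrak_w$ are stable
primes, and $\pfrak_w\subseteq\pfrak_{w'}$ if and only if $w\subseteq w'$. The
ring $C$ is Nagata's example \cite[Appendix, Example 1]{Nag} over the field
$L$. We use the following facts from that source: \emph{$C$ is a noetherian
domain, and its maximal ideals are precisely the $\mfrak_n$.} In particular,
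any set of variables generating a proper ideal of $C$ is indexed by a member
of $\calW$.
\end{note}

\begin{note} \label{valuations}
(i) The map $\sigma$ permutes the monomials of $\Lambda$, acting on their
exponents by the matrix
$\Theta=\left[\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right]$. The
eigenvalues of $\Theta$ are $(1\pm\sqrt5)/2$, so no nonzero vector of $\Z^2$
is fixed by a nonzero power of $\Theta$. In particular, $\sigma^d(z_1)\ne z_1$
for $d\ne0$.

(ii) Let $p$ be a prime element of $\Lambda$. Then $p$ has at least two terms,
so the differences of its exponents form a finite subset of $\Z^2$ containing
a nonzero vector. If $\sigma^d(p)$ is associate to $p$, then $\Theta^d$
permutes this set, and so $d=0$ by (i). Hence $\langle\sigma\rangle$ acts
freely on the associate classes of primes of $\Lambda$.

(iii) Each $f_l$ is a prime of $\Lambda$, since it is monic and linear in
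$z_2$ and is not a monomial. It has $l+1$ terms, and the number of terms is
unchanged by $\sigma$ and by multiplication by units. Together with (ii), this
shows that the primes $\sigma^i(f_l)$, for $i\in\Z$ and $l\ge1$, are pairwise
nonassociate. Let $\nu_{il}:L^\times\rightarrow\Z$ be the $\sigma^i(f_l)$-adic
valuation. Then $\nu_{i+1,l}\,\sigma=\nu_{il}$, and the additive characters
\[ \psi_l=\sum_{i\in\Z}\nu_{il}:L^\times\longrightarrow\Z \]
satisfy $\psi_l\sigma=\psi_l$ and $\psi_l(f_{l'})=\delta_{ll'}$.
\end{note}

\begin{lem} \label{independent}
If $\lambda^s\sigma(a)=a$ for some $a\in L^\times$, then $s=0$ and $a\in k$.
\end{lem}

\begin{proof}
Applying $\psi_{2j}$ gives $s_j=0$ for each $j$, whence $\sigma(a)=a$. The
primes of $\Lambda$ occurring in $a$ then form a finite $\sigma$-invariant set
of associate classes, which is empty by (\ref{valuations}ii). Thus $a$ is a
scalar multiple of a monomial, and (\ref{valuations}i) shows that this
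monomial is $1$.
\end{proof}

\begin{lem} \label{monomial}
{\rm(i)} Every stable $L$-subspace of $C_0$ is spanned by monomials $x^s$.

{\rm(ii)} Every stable ideal $\afrak$ of $C$ is generated by monomials, and
each prime minimal over $\afrak$ has the form $\pfrak_w$.

{\rm(iii)} $(C/\pfrak_w)^\sigma=k$ for all $w\in\calW$.
\end{lem}

\begin{proof}
(i) Let $U$ be a stable subspace, and let $U_0$ be the span of the monomials
lying in $U$. If $U\ne U_0$, choose $u\in U\setminus U_0$ with as few terms as
possible. No monomial occurring in $u$ lies in $U$, so $u$ has at least two
terms. After scaling, $u=x^s+ax^{s'}+\cdots$ with $s'\ne s$ and $a\in
L^\times$. The element $\sigma(u)-\lambda^su$ of $U$ has fewer terms than $u$,
so it lies in $U_0$. It involves only monomials occurring in $u$, so it is
zero. Therefore $\lambda^{s'-s}\sigma(a)=a$, contrary to Lemma
\ref{independent}.

(ii) The ideal $\afrak$ is generated by $\afrak\cap C_0$, to which (i)
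applies. If $\pfrak\supseteq\afrak$ is prime, then $w=\{j\mid x_j\in\pfrak\}$
belongs to $\calW$, and $\afrak\subseteq\pfrak_w\subseteq\pfrak$.

(iii) Set $A=L[x_j\mid j\notin w]$, so that $C/\pfrak_w$ is a subring of the
fraction field of $A$. If $a$ is a fixed element of this field, then $\{b\in
A\mid ba\in A\}$ is a nonzero stable $L$-subspace of $C_0$, and so it contains
a monomial. Thus $a$ is a Laurent polynomial $\sum_s a_sx^s$ with $a_s\in L$.
Now $\lambda^s\sigma(a_s)=a_s$ for all $s$, and Lemma \ref{independent} gives
$a=a_0\in k$.
\end{proof}

\begin{lem} \label{finitefixed}
For every stable ideal $\afrak$ of $C$, the space $(C/\afrak)^\sigma$ is
finite dimensional over $k$.
\end{lem}

\begin{proof}
Otherwise, choose a maximal counterexample $\afrak$, and let $\pfrak_w$ be a
prime minimal over it. By Lemma \ref{monomial}(iii), the natural map
$(C/\afrak)^\sigma\rightarrow(C/\pfrak_w)^\sigma$ has a nonzero element $a$ in
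its kernel. Since $a$ lies in a minimal prime of $C/\afrak$, it is a
zero-divisor. Multiplication by $a$ therefore yields a $\sigma$-equivariant
exact sequence
\[ 0\longrightarrow C/\bfrak\longrightarrow C/\afrak\longrightarrow
C/\cfrak\longrightarrow0, \]
in which $\bfrak$ and $\cfrak$ are stable ideals properly containing $\afrak$.
The two outer terms have finite dimensional fixed spaces. Passage to fixed
points is left exact, so we have a contradiction.
\end{proof}

\section{The Idealizers}

We begin with two general lemmas. They are variants of arguments familiar from
the theory of idealizers (cf.\ \cite{Rob}, \cite{Res}, \cite{Sta},
\cite{Rog}), and we give proofs in the form required here.

\begin{note} \label{idealizer}
Let $S$ be a noetherian domain which is a $k$-algebra, and let $\theta\in S$
be a nonunit such that $S\theta S=S$. Fix an expression
\[ 1=a_1\theta b_1+\cdots+a_r\theta b_r \qquad (a_i,b_i\in S), \]
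and set
\[ M=\theta S, \qquad\qquad R=k+M. \]
Then $R$ is a subalgebra of $S$, and $M$ is an ideal of $R$ with $R/M\cong k$.
Note that $MS=M$ and $SM=S$. Moreover, $S=a_1M+\cdots+a_rM$, so $S$ is a
finitely generated right $R$-module.
\end{note}

\begin{lem} \label{noeth}
In the situation of {\rm(\ref{idealizer})}, the following hold.

{\rm(i)} As a left or right $R$-module, $M$ is projective and is generated by
$r$ elements.

{\rm(ii)} Suppose that the kernel of $\theta$ on each finitely generated left
or right $S$-module is finite dimensional over $k$. Then $R$ is noetherian.

{\rm(iii)} If $S$ is affine, then so is $R$.
\end{lem}

\begin{proof}
(i) For $m=\theta s\in M$, we have
\[ m=\sum_i(\theta a_i)(\theta b_is)=\sum_i(ma_i)(\theta b_i), \]
and all four types of factor lie in $M$. The maps $\theta s\mapsto\theta b_is$
are right $R$-linear, and the maps $m\mapsto ma_i$ are left $R$-linear. Thus
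$M$ has a dual basis of size $r$ on each side.

(ii) Let $I$ be a right ideal of $R$. Then $IM$ is a right ideal of $S$
contained in $I$. It is finitely generated over $S$, and hence over $R$. Since
$I\theta\subseteq IM$, the space $I/IM$ lies in the kernel of $\theta$ on the
cyclic right $S$-module $S/IM$, and so it is finite dimensional. Therefore $I$
is finitely generated, and $R$ is right noetherian.

By symmetry, $k+S\theta$ is left noetherian. In the quotient division ring of
$S$ we have $\theta^{-1}R\theta=k+S\theta$, so $R$ is left noetherian too.

(iii) Let $F$ be a finite generating set for $S$. Given $s_1,\dots,s_n\in F$,
with $n\ge0$, insert the expression for $1$ before, between, and after these
factors. This gives
\[ \theta s_1\cdots s_n=\sum_{i_0,\dots,i_n}(\theta a_{i_0})
(\theta b_{i_0}s_1a_{i_1})\cdots(\theta b_{i_{n-1}}s_na_{i_n})(\theta b_{i_n}). \]
Hence $R$ is generated by the finitely many elements $\theta a_i$, $\theta
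b_i$, and $\theta b_isa_j$, where $s\in F$.
\end{proof}

\begin{lem} \label{primes}
In the situation of {\rm(\ref{idealizer})}, assume that all prime ideals of
$S$ are completely prime. Then $Q\mapsto Q\cap R$ is an isomorphism of
partially ordered sets from $\spec S$ onto $\spec R\setminus\{M\}$. If
$Q+M\ne S$, then $Q\cap R\subseteq M$.
\end{lem}

\begin{proof}
Let $Q\in\spec S$. Then $Q\cap R$ is completely prime, and it does not contain
$M$ because $SM=S$. Since $MQ\subseteq Q\cap R$, we have $Q=SMQ=S(Q\cap R)$.
Thus the map is injective, and it both preserves and reflects inclusions.

Now let $P\ne M$ be a prime of $R$, so that $M\not\subseteq P$. The ideal
$J=SPM$ of $S$ satisfies $MJ=MPM\subseteq P$, whence $J\cap R\subseteq P$. In
particular, $J\ne S$. As $S$ is noetherian, there are primes $Q_1,\dots,Q_m$
of $S$ containing $J$ whose product lies in $J$. Then
\[ (Q_1\cap R)\cdots(Q_m\cap R)\subseteq J\cap R\subseteq P, \]
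so $Q_i\cap R\subseteq P$ for some $i$. On the other hand, $PM\subseteq J\cap
R\subseteq Q_i\cap R$ and $M\not\subseteq Q_i\cap R$, so $P\subseteq Q_i\cap
R$. This proves surjectivity.

Finally, an element of $Q\cap R$ outside $M$ has the form $\alpha+m$ with
$\alpha\in k^\times$ and $m\in M$, and its existence forces $Q+M=S$.
\end{proof}

\begin{note} \label{admissible}
Let $T$ be a ring containing $C$ as a central subring, and suppose that
$\sigma$ has been extended to an automorphism of $T$. We call $T$
\emph{admissible} if it satisfies the following conditions.

(a) $T$ is noetherian, and it has a $C$-basis containing $1$.

(b) $T/\pfrak_wT$ is a domain for each $w\in\calW$.

(c) Each stable left or right ideal of $T$ equals $\afrak T$ for some ideal
$\afrak$ of $C$.

(d) $(T/\afrak T)^\sigma=(C/\afrak)^\sigma$ for each stable ideal $\afrak$ of
$C$.

By (a), $\afrak T\cap C=\afrak$, so the ideal $\afrak$ in (c) is stable.
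Clearly $C$ itself is admissible, and this case suffices for Corollary
\ref{maincor}. The extra generality is for use in Section 5.

For the rest of this section, let $T$ be admissible, and set
\[ S=T[t^{\pm1};\sigma], \qquad \theta=t-1, \qquad M=\theta S, \qquad R=k+M. \]
Then $S$ is a noetherian domain in which $\theta$ is not a unit. Also,
\[ \theta z_1-z_2\theta=z_2-z_1\in L^\times. \]
Hence we are in the situation of (\ref{idealizer}), with $r=2$. When $T=C$,
the ring $S$ is a localization of the quantum affine space with relations
$x_ix_j=x_jx_i$ and $tx_j=\lambda_jx_jt$, in which $t$ also acts on the
coefficient field $L$.
\end{note}

\begin{lem} \label{specS}
The prime ideals of $S$ are precisely the $\pfrak_wS$, for $w\in\calW$. Each
of them is completely prime and satisfies $\pfrak_wS+M\ne S$.
\end{lem}

\begin{proof}
By (\ref{admissible}b), the ring $S/\pfrak_wS=(T/\pfrak_wT)[t^{\pm1};\sigma]$
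is a domain. Comparison of highest and lowest powers of $t$ shows that $t-1$
has no right inverse in it. This proves the second sentence.

Let $Q$ be a prime of $S$. Then $Q\cap T$ is stable, so $Q\cap T=\afrak T$ for
a stable ideal $\afrak$ of $C$. We claim that $Q=\afrak S$. If not, choose a
nonzero element $b=\sum_{i=0}^d b_it^i$ of $Q/\afrak S$, with $b_i\in T/\afrak
T$ and $d$ minimal. Then $b_d\ne0$, and $d>0$ because $Q\cap T=\afrak T$.
Consider
\[ (bz_1-z_1b)t^{-1}=\sum_{i=1}^d b_i\bigl(\sigma^i(z_1)-z_1\bigr)t^{i-1}. \]
This element of $Q/\afrak S$ is nonzero, since $\sigma^d(z_1)-z_1\in L^\times$
by (\ref{valuations}i). That contradicts the minimality of $d$ and proves the
claim.

By Lemma \ref{monomial}(ii), $\afrak$ is generated by monomials. Each $x_j$ is
normal in $S$, so a monomial lying in $Q$ is divisible by a variable lying in
$Q$. Thus $\afrak=Q\cap C$ is a proper ideal generated by variables, and
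$\afrak=\pfrak_w$ for some $w\in\calW$ by (\ref{nagata}).
\end{proof}

\begin{lem} \label{kernel}
The kernel of $\theta$ on any finitely generated left or right $S$-module is
finite dimensional over $k$.
\end{lem}

\begin{proof}
We treat a right module $X$; the other case is symmetric. The kernel in
question is $V=\{v\in X\mid vt=v\}$. For $v\in V$ and $a\in T$, we have
\[ vS=vT \qquad\qquad\text{and}\qquad\qquad (va)t=v\,\sigma^{-1}(a). \]
Since $X$ is noetherian, $VS=v_1T+\cdots+v_mT$ for some $v_1,\dots,v_m\in V$.
The sums $X_i=v_1T+\cdots+v_iT$, with $X_0=0$, are $S$-submodules. The right
ideal
\[ I_i=\{a\in T\mid v_ia\in X_{i-1}\} \]
is therefore stable, and $X_i/X_{i-1}\cong T/I_i$, with $t$ acting as
$\sigma^{-1}$. By (\ref{admissible}c,d) and Lemma \ref{finitefixed}, each
$(T/I_i)^\sigma$ is finite dimensional. Since $V\subseteq X_m$, left exactness
of fixed points gives $\dim_kV\le\sum_i\dim_k(T/I_i)^\sigma<\infty$.
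\end{proof}

We can now assemble the main theorem.

\begin{thm} \label{mainthm}
Let $T$ be admissible, let $S=T[t^{\pm1};\sigma]$, and set $M=(t-1)S$ and
$R=k+M$.

{\rm(i)} $R$ is a left and right noetherian domain, and $R/M\cong k$.

{\rm(ii)} On each side, $M$ is a projective $R$-module with two generators.

{\rm(iii)} The prime ideals of $R$ are $M$ and the ideals $P_w=\pfrak_wS\cap
R$, for $w\in\calW$. Every $P_w$ is properly contained in $M$, and
$P_w\subseteq P_{w'}$ if and only if $w\subseteq w'$.

{\rm(iv)} $M$ is the unique maximal ideal of $R$, and it has infinite height.
\end{thm}

\begin{proof}
Parts (i) and (ii) follow from (\ref{admissible}) and Lemmas \ref{noeth} and
\ref{kernel}. Part (iii) follows from Lemmas \ref{primes} and \ref{specS},
since $\pfrak_wS\cap C=\pfrak_w$. By (iii), $M$ contains every prime of $R$.
For each $n$, choose subsets $\varnothing=w_0\subsetneq
w_1\subsetneq\cdots\subsetneq w_n=B_n$. Then
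\[ 0=P_{w_0}\subsetneq P_{w_1}\subsetneq\cdots\subsetneq P_{w_n}\subsetneq M \]
is a chain of primes of length $n+1$, which proves (iv).
\end{proof}

Taking $T=C$, we obtain the following.

\begin{cor} \label{maincor}
Over every field $k$, the algebra $k+(t-1)C[t^{\pm1};\sigma]$ is a left and
right noetherian domain with a prime ideal of infinite height. \qed
\end{cor}

A single relation among the parameters can destroy the noetherian property.

\begin{exam}
Alter (\ref{setup}iii) so that $\lambda_1=\lambda_2$, and define $S$, $M$, $R$
as before, with $T=C$. We are still in the situation of (\ref{idealizer}).
Since $1$ and $2$ lie in different blocks, $x_1+x_2$ is a unit of $C$. The
element $c=x_1(x_1+x_2)^{-1}$ is transcendental over $k$ and fixed by
$\sigma$, so it commutes with $\theta$. The image of $k[c]$ in $S/M$ is then
an infinite dimensional subspace annihilated on the right by $M$. It is thus a
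right $R$-submodule of $S/M$ which is not finitely generated. As $S/M$ is a
finitely generated right $R$-module, $R$ is not right noetherian.
\end{exam}

\section{Generic Quantum Tori of Infinite Rank}

An affine example requires an admissible ring larger than $C$. It will be a
quantum torus in infinitely many variables, and the point to be checked is
that such a ring can be noetherian.

\begin{note} \label{torus}
(i) Let $D$ be a commutative ring, and let $\bfq=(q_{ij})_{i,j\in\Z}$ be a
matrix of units of $D$ with $q_{ii}=1$ and $q_{ji}=q_{ij}^{-1}$. Let
\[ T=D_\bfq[\,y_i^{\pm1}\mid i\in\Z\,] \]
be the $D$-algebra generated by units $y_i$ subject to $y_iy_j=q_{ij}y_jy_i$.
This is a twisted group algebra of the free abelian group $\Gamma$ of finitely
supported functions $\Z\rightarrow\Z$. The ordered monomials $y^g$, for
$g\in\Gamma$, form a $D$-basis. If $D$ is a domain then so is $T$, because
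$\Gamma$ can be ordered.

(ii) For a finite set $Y\subset\Z$, let $T_Y$ be the $D$-subalgebra generated
by the $y_i^{\pm1}$ with $i\in Y$. It is an iterated skew-Laurent extension of
$D$, so it is noetherian if $D$ is. Let $\Gamma^Y$ be the group of those
$g\in\Gamma$ which vanish on $Y$. Then
\[ T=\bigoplus_{g\in\Gamma^Y}T_Yy^g \qquad\qquad\text{and}\qquad\qquad
T_Yy^g=y^gT_Y. \]

(iii) We call $\bfq$ \emph{generic} if, for each maximal ideal $\mfrak$ of
$D$, the images in $D/\mfrak$ of the $q_{ij}$ with $i<j$ are multiplicatively
independent. This property passes to factor rings of $D$. If $D$ is a domain,
it also passes to the fraction field.
\end{note}

\begin{note} \label{MP}
We use the following theorem of McConnell and Pettit \cite[Corollary
3.10]{McCPet}. \emph{A quantum torus of finite rank $n\ge2$ over a field,
whose $n(n-1)/2$ parameters are multiplicatively independent, is a hereditary
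noetherian domain.} Over such a domain, the factor module by any nonzero
one-sided ideal has finite length \cite[\S5.4]{McCRob}.
\end{note}

\begin{lem} \label{fieldcase}
If $D$ is a field and $\bfq$ is generic, then $T$ is right noetherian.
\end{lem}

\begin{proof}
Let $Y\subset\Z$ be finite with $|Y|\ge2$, and let $W$ be a simple right
$T_Y$-module. We first show that $W\otimes_{T_Y}T$ is a simple $T$-module. As
a $T_Y$-module it is the direct sum of the simple modules $W\otimes y^g$, for
$g\in\Gamma^Y$, and these are permuted transitively by the monomials. It
suffices to prove that they are pairwise nonisomorphic, since then every
nonzero submodule contains one of them.

Suppose that two of them are isomorphic. After conjugating the isomorphism by
right multiplication by a monomial, we obtain a $T_Y$-isomorphism
$\alpha:W\rightarrow W\otimes y$, where $y=y^g$ for some nonzero
$g\in\Gamma^Y$. The subalgebra $T'=T_Y[y^{\pm1}]$ is a quantum torus of rank
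$|Y|+1$. Its parameters are the $q_{ii'}$, for $i<i'$ in $Y$, and the products
$\prod_jq_{ij}^{g(j)}$, for $i\in Y$. These involve disjoint nonempty sets of
our independent parameters, so they are independent. As $T_Y$ is not a
division ring, $W\cong T_Y/K$ with $K\ne0$. By (\ref{MP}), the $T'$-module
\[ W'=W\otimes_{T_Y}T'=\bigoplus_{m\in\Z}W\otimes y^m\cong T'/KT' \]
has finite length. Now $\alpha$ extends to an endomorphism $\phi$ of $W'$,
which maps each $W\otimes y^m$ bijectively onto $W\otimes y^{m+1}$. Hence
$1+\phi$ sends every nonzero element to one with at least two nonzero
components. So $1+\phi$ is injective but not surjective, which is impossible
for a module of finite length. Thus $W\otimes_{T_Y}T$ is simple.

Any nonzero $a\in T$ lies in some $T_Y$ as above, and $T_Y/aT_Y$ has finite
length by (\ref{MP}). Since $T$ is free over $T_Y$, it follows that
$T/aT\cong(T_Y/aT_Y)\otimes_{T_Y}T$ has finite length. Therefore every right
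ideal containing $a$ is finitely generated.
\end{proof}

\begin{thm} \label{torusthm}
If $D$ is a commutative noetherian ring and $\bfq$ is generic, then
$T=D_\bfq[\,y_i^{\pm1}\mid i\in\Z\,]$ is noetherian.
\end{thm}

\begin{proof}
The opposite ring of $T$ has the same form, so we need only consider right
ideals. By noetherian induction, we may assume that $D\ne0$ and that $T/cT$ is
right noetherian for all nonzero $c\in D$. If $bc=0$ for some nonzero $b,c\in
D$, then $bT$ is a cyclic $(T/cT)$-module. In that case $bT$ and $T/bT$ are
both noetherian, and we are done. So assume that $D$ is a domain, with
fraction field $F$.

Let $I$ be a right ideal of $T$. By Lemma \ref{fieldcase}, the extension of
$I$ to $T\otimes_DF$ is generated by finitely many elements of $I$. These lie
in some $T_Y$, where they generate a right ideal $I_0$. Then $I_0T\subseteq
I$, and $I/I_0T$ is a torsion $D$-module.

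Let $N=T_Y/I_0$, and let $N_0$ be its $D$-torsion submodule. Since $T_Y$ is
noetherian and $D$ is central, $N_0$ is a finitely generated $T_Y$-module, and
so it is annihilated by some nonzero $c\in D$. The $D$-torsion submodule of
\[ T/I_0T\cong\bigoplus_{g\in\Gamma^Y}N\otimes y^g \]
is $N_0\otimes_{T_Y}T$. This is a finitely generated $(T/cT)$-module, hence
noetherian, and it contains $I/I_0T$. Thus $I/I_0T$ is finitely generated, and
so is $I$.
\end{proof}

\section{Finitely Generated Examples}

Assume now that $k$ is countable, so that $C$ is countable too. We encode the
units of $C$ in the parameters of a quantum torus over $C$, from which they
can be recovered as commutators. The use of a shift to generate infinitely
many commutators from two elements goes back to Hall's centre-by-metabelian
groups \cite{Hal}. Much as in \cite[\S2]{GooLet}, we choose the parameters with
the help of auxiliary polynomials, so that they stay independent under
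specialization.

\begin{note} \label{parameters}
(i) Let $E=L(x_1,x_2,\dots)$ be the fraction field of $C$. Identify
$C/\mfrak_n$ with the stable subfield $L(x_j\mid j\notin B_n)$ of $E$, and let
$\pi_n:C\rightarrow E$ be the resulting map, which sets the variables indexed
by $B_n$ equal to $0$. Note that $\pi_n\sigma=\sigma\pi_n$.

(ii) Extend each $\nu_{il}$ to the Gauss valuation on $E$. Thus the value of a
nonzero polynomial in the $x_j$ is the least value of its coefficients. If $l$
is odd, then $\nu_{il}(\lambda_j)=0$ for all $i$ and $j$, and so
\[ \nu_{i+1,l}\,\sigma=\nu_{il} \quad\text{on } E^\times
\qquad\qquad (l\text{ odd}). \]

(iii) List the units of $C$ as $u_1,u_2,\dots$. Each $u_m$ involves only
finitely many variables, so $\pi_n(u_m)=u_m$ for all large $n$. Hence
$\{\pi_n(u_m)\mid n\ge1\}$ is a finite subset of $E^\times$, and only finitely
many of the valuations $\nu_{il}$ take a nonzero value on it. We may therefore
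choose odd integers $0<l_1<l_2<\cdots$ such that
\[ \nu_{i,l_m}\bigl(\pi_n(u_{m'})\bigr)=0 \qquad\text{for all } m'\le m,\
i\in\Z,\ n\ge1. \]

(iv) Set $q_m=f_{l_m}u_m^{-1}$, a unit of $C$, and define $\bfq$ by
\[ q_{i,i+m}=\sigma^i(q_m) \qquad\qquad (i\in\Z,\ m\ge1). \]
Let $T=C_\bfq[\,y_i^{\pm1}\mid i\in\Z\,]$. Since $\sigma(q_{ij})=q_{i+1,j+1}$,
we can extend $\sigma$ to an automorphism of $T$ with $\sigma(y_i)=y_{i+1}$.
\end{note}

\begin{lem} \label{generic}
The matrix $\bfq$ is generic.
\end{lem}

\begin{proof}
By (\ref{nagata}), it is enough to consider the maps $\pi_n$. Suppose there is
a nontrivial finite relation
\[ \prod_{i',m'}\pi_n(q_{i',i'+m'})^{e(i',m')}=1. \]
Choose $(i,m)$ such that $e(i,m)\ne0$, with $m$ as large as possible. For
$m'\le m$ and $i'\in\Z$, (\ref{parameters}) and (\ref{valuations}iii) give
\[ \nu_{i,l_m}\bigl(\pi_n(q_{i',i'+m'})\bigr)
=\nu_{i-i',l_m}\bigl(\pi_n(q_{m'})\bigr)
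=\nu_{i-i',l_m}(f_{l_{m'}})=\delta_{ii'}\delta_{mm'}. \]
Applying $\nu_{i,l_m}$ to the relation yields $e(i,m)=0$, a contradiction.
\end{proof}

\begin{lem} \label{Tadmissible}
The ring $T$ of {\rm(\ref{parameters}iv)} is admissible.
\end{lem}

\begin{proof}
Conditions (\ref{admissible}a,b) follow from (\ref{torus}i), Theorem
\ref{torusthm}, and Lemma \ref{generic}.

For (c), let $I$ be a stable right ideal; left ideals are handled in the same
way. As $T$ is noetherian, $I=(I\cap T_Y)T$ for some finite $Y\subset\Z$.
Choose a translate $Z$ of $Y$ which is disjoint from $Y$. Applying a power of
$\sigma$, we find that
\[ I=(I\cap T_Z)T=\bigoplus_{g\in\Gamma^Z}(I\cap T_Z)y^g. \]
An element of $I\cap T_Y$ has the form $\sum_gc_gy^g$ with $c_g\in C\subseteq
T_Z$, where each $g$ is supported in $Y$ and so lies in $\Gamma^Z$. By the
displayed decomposition, every $c_g$ lies in $I$. Therefore $I=(I\cap C)T$.

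For (d), write $T/\afrak T=\bigoplus_{g\in\Gamma}(C/\afrak)y^g$. The map
$\sigma$ permutes these summands by shifting $g$, and every nonzero $g$ has an
infinite orbit. A fixed element has finite support, so it lies in the summand
with $g=0$.
\end{proof}

\begin{thm} \label{affinethm}
Over every countable field $k$, there is a finitely generated $k$-algebra $R$
which is a left and right noetherian domain and has a maximal ideal of
codimension one and infinite height. All the conclusions of Theorem
{\rm\ref{mainthm}} hold for $R$.
\end{thm}

\begin{proof}
Take $T$ as in (\ref{parameters}iv). By Lemma \ref{Tadmissible}, Theorem
\ref{mainthm} applies to $S=T[t^{\pm1};\sigma]$ and $R=k+(t-1)S$. By Lemma
\ref{noeth}(iii), it remains to show that $S$ is affine.

Let $S'$ be the $k$-subalgebra generated by $z_1$, $z_2$, $y_0^{\pm1}$, and
$t^{\pm1}$. It contains $y_i^{\pm1}=t^iy_0^{\pm1}t^{-i}$ for all $i\in\Z$.
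Hence it contains
\[ q_m^{-1}=y_my_0y_m^{-1}y_0^{-1} \]
for all $m\ge1$. Since $f_{l_m}\in k[z_1,z_2]$, it also contains
$u_m=f_{l_m}q_m^{-1}$. Thus $S'$ contains every unit of $C$. In particular, it
contains $L$, the inverses of all the elements inverted in (\ref{setup}vi),
and the elements $1+x_j$. These generate $C$ as a ring, and so $S'=S$.
\end{proof}

\begin{note}
(i) When $k$ is a finite field, the algebra $R$ of Theorem \ref{affinethm} is
finitely generated as a ring, and its prime of infinite height has finite
index.

(ii) The construction cannot give an affine example over an uncountable
algebraically closed field $k$. Bell \cite[Corollary 1.3]{Bel} proved that,
over such a field, all subfields of the quotient division algebra of a
countably generated noetherian domain are finitely generated extensions of
$k$. The quotient division algebras of our rings contain the field $E$, which
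is not. Whether primes in affine noetherian algebras over such fields have
finite height is not decided here.
\end{note}

\begin{thebibliography}{99}

\bibitem{Bel} J. P. Bell, \emph{Noetherian algebras over algebraically closed
fields}, J. Algebra {\bf 310} (2007), 148--155; arXiv:math/0606209.

\bibitem{GooLet} K. R. Goodearl and E. S. Letzter, \emph{Semiclassical limits
of quantum affine spaces}, Proc. Edinburgh Math. Soc. {\bf 52} (2009),
387--407; arXiv:0708.1091.

\bibitem{GooWar} K. R. Goodearl and R. B. Warfield, Jr., \emph{An Introduction
to Noncommutative Noetherian Rings}, 2nd ed., Cambridge Univ. Press,
Cambridge, 2004.

\bibitem{Hal} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc.
London Math. Soc. (3) {\bf 4} (1954), 419--436.

\bibitem{Jat} A. V. Jategaonkar, \emph{A counter-example in ring theory and
homological algebra}, J. Algebra {\bf 12} (1969), 418--440.

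\bibitem{McCPet} J. C. McConnell and J. J. Pettit, \emph{Crossed products and
multiplicative analogues of Weyl algebras}, J. London Math. Soc. (2) {\bf 38}
(1988), 47--55.

\bibitem{McCRob} J. C. McConnell and J. C. Robson, \emph{Noncommutative
Noetherian Rings}, revised ed., Amer. Math. Soc., Providence, 2001.

\bibitem{Nag} M. Nagata, \emph{Local Rings}, Interscience, New York, 1962.

\bibitem{Res} R. Resco, \emph{Affine domains of finite Gelfand--Kirillov
dimension which are right, but not left, noetherian}, Bull. London Math. Soc.
{\bf 16} (1984), 590--594.

\bibitem{Rob} J. C. Robson, \emph{Idealizers and hereditary Noetherian prime
rings}, J. Algebra {\bf 22} (1972), 45--81.

\bibitem{Rog} D. Rogalski, \emph{Idealizer rings and noncommutative projective
geometry}, J. Algebra {\bf 279} (2004), 791--809.

\bibitem{Sma} L. W. Small, \emph{Prime ideals in Noetherian PI-rings}, Bull.
Amer. Math. Soc. {\bf 79} (1973), 421--422.

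\bibitem{Sta} J. T. Stafford, \emph{On the ideals of a Noetherian ring},
Trans. Amer. Math. Soc. {\bf 289} (1985), 381--392.

\end{thebibliography}

\end{document}
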